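\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\defn}{\textsf}

\title{Percolation in three dimensions is not mean-field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the mean-field lower bounds on the susceptibility and on
the volume of the critical cluster are not sharp for Bernoulli bond
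percolation on $\Z^3$, even if logarithmic corrections are allowed.
Along a sequence of scales $n$, each is exceeded by a factor
$\exp(c(\log n)^{1/3})$. The same factor improves the classical lower
bound $1/n$ on the one-arm probability.
\end{abstract}

\maketitle

\section{Introduction}

Consider Bernoulli bond percolation with parameter $p$ on $\Z^d$,
$d\ge2$. Write $\cC(0)$ for the cluster of the origin and $\chi(p)$ for
its expected size. In every dimension, $\chi(p)$ is at least of order
$(p_c-p)^{-1}$ \cite{AN84}, and the probability at $p_c$ that
$|\cC(0)|\ge n$ is, in an averaged sense, at least of order $n^{-1/2}$
\cite{AB87}. These are the \defn{mean-field bounds}: they give the true
orders of magnitude on a regular tree. They are sharp for $d\ge11$
\cite{AN84,BA91,HS90,FH17}. For $d=2$ they are known not to be, by
arguments that rest on planarity \cite{Kes87}. We prove that neither
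bound is sharp for $d=3$, and that no power of a logarithm can make up
the difference. This is Theorem~\ref{thm:main} below. To our knowledge,
it was not known before that $(p_c-p)\chi(p)$ is unbounded on $\Z^3$.

Our starting point is the work of Benjamini and Tassion \cite{BT} on
sprinkling. They replaced a planar argument by one that works in all
dimensions, with two further goals in view: the absence of an infinite
cluster at criticality, and quantitative estimates that do not depend on
the symmetries of the lattice. Proofs of the first statement have now
been given, following a reduction of Kozma and Nitzan (see
\cite{KN24,Gou26,OAI26}). Sprinkling has also led to supercritical
sharpness on all transitive graphs \cite{DERST26}, and to sharp
near-critical estimates in high dimensions \cite{GHL26}. Here we take up
the next question in dimension three, namely whether the phase transition
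differs from that of a tree. We borrow two devices from \cite{BT}: the
comparison of nearby parameters, and the choice of a good window among
many nested scales by the pigeonhole principle.

The closest earlier results are the hyperscaling inequalities of Chayes
and Chayes \cite{CC87} and Tasaki \cite{Tas87}. They show that for $d<6$
the critical exponents cannot all take their mean-field values, but they
leave open the possibility that only the exponents measuring distances
differ. On $\Z^3$, the values $\gamma=1$, $\delta=2$ and $\nu=\eta=1$
satisfy with equality the hyperscaling inequality of Hutchcroft
\cite{Hut21}, the two-point bound of Hammersley \cite{Ham57}, and the
one-arm bound of Dewan and Muirhead \cite{DM23}. These values describe
critical clusters that branch like trees and whose paths are nearly
straight. This is the picture that we rule out.

Nearly straight behaviour has been excluded for self-avoiding walk by
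Duminil-Copin and Hammond \cite{DH13}, and for the Ising model by
Duminil-Copin and Panis \cite{DP25}. Both proofs use reflections of the
lattice. Ours uses only translations and the exchange of the two ends of
a path.

\subsection{Main results}

From now on $d=3$. The notation is collected in
Section~\ref{sec:notation}. For $c>0$, set
\[
  f_c(n)=\exp\big(c(\log n)^{1/3}\big).
\]

\begin{theorem}\label{thm:main}
There exists $c>0$ such that, for Bernoulli bond percolation on $\Z^3$,
each of the following holds for infinitely many integers $n$.
\begin{enumerate}[(i)]
\item\label{it:chi} $\chi(p_c-1/n)\ge n\,f_c(n)$.
\item\label{it:vol} $\PP_{p_c}[\,|\cC(0)|\ge n\,]\ge n^{-1/2}f_c(n)$.
\item\label{it:arm} $\PP_{p_c}[\,0\lr\partial\Lambda_n\,]\ge n^{-1}f_c(n)$.
\end{enumerate}
\end{theorem}

The theorem is unconditional. Item~(\ref{it:arm}) should be compared with
the lower bound $c/n$ that follows from \cite{Ham57}.

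\medskip
\noindent\textbf{Remarks.}

\textbf{a.} The function $f_c$ grows faster than every power of $\log n$.
Suppose that the three quantities in the theorem are of order
$n^{\gamma}$, $n^{-1/\delta}$ and $n^{-\zeta}$ up to powers of $\log n$,
as is generally expected. Then the theorem gives the strict inequalities
$\gamma>1$, $\delta>2$ and $\zeta<1$.

\textbf{b.} Without such an assumption we do not obtain these strict
inequalities, since $f_c$ grows more slowly than every power of $n$. Nor
do we obtain the bounds for all large $n$.

\subsection{Questions}

Our proof gains a constant factor at each of many scales, but these
scales have to be far apart. A gain at a positive fraction of all dyadic
scales would answer the following question.

\begin{question}
Is there $a>0$ such that $\chi(p_c-1/n)\ge n^{1+a}$ on $\Z^3$ for all
large $n$?
\end{question}

Mean-field behaviour on $\Z^d$ would force open paths of length $n$ to
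reach distance about $n^{3/d}$. For $d=3$ such paths are ballistic, and
this is what we exploit. For $d=4,5$ they are only superdiffusive.

\begin{question}
Is $(p_c-p)\chi(p)$ unbounded in dimensions $4$ and $5$?
\end{question}

\subsection{Organization of the paper}

\noindent\textbf{Constants.} The letters $c$ and $C$ stand for absolute
positive constants, whose values may change from line to line. They do not
depend on $p$, or on the numbers $N$ and $K$ below.

In Section~\ref{sec:porous} we prove a deterministic bound on the number
of ``porous'' points in a finite cluster. Section~\ref{sec:key} is the
core of the paper and contains the proof of the following lemma.

\begin{lemma}\label{lem:key}
There exist constants $C_0$ and $N_0$ with the following property. Let
$N\ge N_0$ be an integer and let $K\ge(\log N)^2$. If
\begin{equation}\label{eq:H}
  \chi(p_c-1/r)\le Kr\qquad\text{for every }r\in[10,N^2],
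\end{equation}
then $\log N\le C_0(\log K)^3$.
\end{lemma}

Here is the idea. In dimension three, \eqref{eq:H} and a volume count
force open paths of length about $n$ to travel a distance about $n$, up
to powers of $K$. Choose a direction and call the corresponding coordinate
the height. A path that climbs to a vertex $b$ must enter, for each level
$s$, the cluster of $b$ in the half-space above $s$. There are so many of
these entrances that the vertices where they occur, the \emph{pioneers},
must make up a fraction $K^{-C}$ of the cluster of $b$.

On the other hand, almost all the volume near the path lies on side
branches. From a point of such a branch, one typically has to go down in
order to reach the top of the path, or to go up in order to reach its
bottom. Exchanging the two ends of the path exchanges these two
possibilities, so the first occurs half of the time. Points of the first
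kind are not pioneers. The proportion of pioneers therefore drops by a
constant factor at each of many scales, and the number of these scales
cannot exceed $C\log K$.

Theorem~\ref{thm:main} is derived from Lemma~\ref{lem:key} in
Section~\ref{sec:theorem}.

\subsection{Notation, definitions}\label{sec:notation}

We write $\PP_p$ and $\EE_p$ for Bernoulli bond percolation on $\Z^3$,
$\cC(x)$ for the cluster of $x$, and $\tau_p(x)=\PP_p[0\lr x]$. Thus
$\chi(p)=\sum_x\tau_p(x)$. We set $\Lambda_n=[-n,n]^3\cap\Z^3$ and
$\partial\Lambda_n=\Lambda_n\setminus\Lambda_{n-1}$, and $|x|$ is the
Euclidean norm. Paths are self-avoiding, and the length $|\gamma|$ of a
path is its number of edges. The \defn{cluster of $x$ in $S$} is the set
of vertices joined to $x$ by an open path with all its vertices in $S$.

Given a unit vector $v\in\R^3$, the \defn{height} of a vertex is
$h(x)=x\cdot v$. The heights of two neighbours differ by at most $1$. If
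$v$ is uniform on the sphere, then $h(x)$ is uniform on $[-|x|,|x|]$.

We use the BK inequality and the bounds $1/5\le p_c\le1/2$
(see \cite{Gri99}), and the following three results.

\begin{enumerate}[(R1)]
\item \cite{AN84,AB87} For $p<p_c$, we have $c/(p_c-p)\le\chi(p)<\infty$.
\item \cite[Theorem 2.2]{Hut21} Let $\Lambda\subset\Z^3$ be finite and
let $Y=\max_x|\cC(x)\cap\Lambda|$. If $M$ is an integer with
$\PP_p[Y\ge M]\le1/e$, then $\PP_p[Y\ge\alpha M]\le e^{-\alpha/9}$ for
every $\alpha\ge1$.
\item \cite{Van25} Let $p\in(0,1)$ and $\lambda>0$, and set
$\mathsf m=\EE_p[1-e^{-\lambda|\cC(0)|}]$ and $q=p(1-\mathsf m)$. For
every integer $V\ge1$,
\[
  \PP_q[|\cC(0)|\ge V]\le\frac{e^{-\lambda V}}{1-\mathsf m}\,
  \PP_p[|\cC(0)|\ge V].
\]
\end{enumerate}
The last of these is needed only for Items~(\ref{it:vol})
and~(\ref{it:arm}).

\section{Porous points in a finite cluster}\label{sec:porous}

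There is no randomness in this section. Fix a percolation configuration,
a vertex $b$ whose cluster is finite, and a unit vector $v$. Fix also a
real number $u$ and positive numbers $m_0<m_1<\dots<m_k$, each of which
is an integer multiple of the previous one. For $s\in\R$, let $t_j(s)$
be the smallest element of $u+m_j\Z$ that is strictly larger than $s$.
Then
\[
  s<t_0(s)\le t_1(s)\le\dots\le t_k(s),\qquad t_j(s)\le s+m_j .
\]
Let $\cK_s$ be the cluster of $b$ in the half-space $\{h\ge s\}$, with
$\cK_s=\emptyset$ if $h(b)<s$. These sets grow as $s$ decreases.

A \defn{pioneer} is a pair $(z,s)$ with $z\in\cK_s$ and $h(z)<t_0(s)$.
For $0\le j\le k$, its \defn{cell} $Q_j(z,s)$ is the cluster of $z$ in
the slab $\{s\le h<t_j(s)\}$. It is a subset of $\cK_s$. For
$1\le j\le k$, a vertex $y\in\cC(b)$ is \defn{$j$-late} if
\[
  y\notin\cK_{h(y)-m_{j-1}} .
\]
In words, every open path from $y$ to $b$ goes more than $m_{j-1}$ below
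$y$. A pioneer is \defn{$j$-porous} if at least one third of the vertices
of $Q_j(z,s)$ are $j$-late.

\begin{proposition}\label{prop:porous}
Let $\ell\ge0$. Let $P$ be the set of vertices $z$ for which some pioneer
$(z,s)$ is $j$-porous for at least $\ell$ values of $j\in\{1,\dots,k\}$.
Then
\[
  |P|\le(2/3)^{\ell}\,|\cC(b)| .
\]
\end{proposition}

This is in the spirit of the dimension bounds for mean porous sets in
geometric measure theory \cite{KR97}, with slab clusters in the place of
balls. We first record three properties of cells.

\begin{lemma}\label{lem:cells}
Let $1\le j\le k$.
\begin{enumerate}[(a)]
\item We have $Q_{j-1}(z,s)\subset Q_j(z,s)$, and $Q_{j-1}(z,s)$
contains no $j$-late vertex.
\item Two cells $Q_j(z,s)$ and $Q_j(z',s')$ are either disjoint or nested.
\item For fixed $s$, the set of $z$ such that $(z,s)$ is a $j$-porous
pioneer is determined by $\cK_s$ and the states of the edges inside
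$\cK_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inclusion in (a) is clear. If $y\in Q_{j-1}(z,s)$, then
$h(y)-m_{j-1}<s$, so that $y\in\cK_s\subset\cK_{h(y)-m_{j-1}}$.

For (b), the two slabs are disjoint if $t_j(s)\ne t_j(s')$. Otherwise one
contains the other, and each cluster of the smaller slab lies in a single
cluster of the larger one.

For (c), the cells are determined by the given data, so consider the
lateness of a vertex $y\in\cK_s$. If $h(y)-m_{j-1}\le s$, then $y$ is not
$j$-late. If $h(y)-m_{j-1}>s$, then $\cK_{h(y)-m_{j-1}}$ is a subset of
$\cK_s$ and is determined by the open edges inside $\cK_s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:porous}]
For a pioneer $\pi$, let $N_j(\pi)$ be the number of
$i\in\{j+1,\dots,k\}$ such that $\pi$ is $i$-porous. Let $U_j$ be the
union of the cells $Q_j(\pi)$ over all pioneers. Define
\[
  F_j(y)=\max\{N_j(\pi):y\in Q_j(\pi)\}\quad\text{for }y\in U_j,
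  \qquad
  \Phi_j=\sum_{y\in U_j}(3/2)^{F_j(y)} .
\]
We have $\Phi_0\ge(3/2)^\ell|P|$ and $\Phi_k=|U_k|\le|\cC(b)|$. It is
therefore enough to show that $\Phi_{j-1}\le\Phi_j$ for $1\le j\le k$.

Let $L$ be the set of $j$-late vertices in $U_j$. By
Lemma~\ref{lem:cells}(a), $U_{j-1}\subset U_j\setminus L$, and
$F_{j-1}\le F_j+1$ on $U_{j-1}$. Let $G$ be the set of $y\in U_{j-1}$ with
$F_{j-1}(y)=F_j(y)+1$. Each $y\in G$ belongs to the cell $Q_j(\pi)$ of a
$j$-porous pioneer $\pi$ with $N_j(\pi)=F_j(y)$.

Fix an integer $i\ge0$, and let $D_i$ be the union of the cells
$Q_j(\pi)$ over the $j$-porous pioneers with $N_j(\pi)\ge i$. By
Lemma~\ref{lem:cells}(b), $D_i$ is a disjoint union of some of these
cells. Hence at least one third of its vertices are $j$-late. Moreover,
$F_j\ge i$ on $D_i$. This gives
\[
  |\{y\in G:F_j(y)\ge i\}|\le|D_i\setminus L|\le2|D_i\cap L|
  \le2\,|\{y\in L:F_j(y)\ge i\}| .
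\]
The function $(3/2)^{F_j}$ is a combination, with positive coefficients,
of the indicators of $\{F_j\ge i\}$. Therefore
$\sum_G(3/2)^{F_j}\le2\sum_L(3/2)^{F_j}$, and
\[
  \Phi_{j-1}\le\sum_{y\in U_j\setminus L}(3/2)^{F_j(y)}
  +\frac12\sum_{y\in G}(3/2)^{F_j(y)}\le\Phi_j . \qedhere
\]
\end{proof}

\section{Proof of Lemma~\ref{lem:key}}\label{sec:key}

Throughout this section $N$ is large, $K\ge(\log N)^2$, and \eqref{eq:H}
holds. We may assume that
\begin{equation}\label{eq:small}
  \log N\ge(\log K)^3,
\end{equation}
since otherwise there is nothing to prove. Thus $K$ exceeds any given
constant, any fixed power of $K$ is smaller than $\sqrt N$, and $e^{-cK}$
is smaller than any fixed negative power of $N$. We use these facts
without comment, and we do not try to optimize the powers of $K$.

\subsection{Consequences of the hypothesis}

The estimates in the next lemma are obtained by known methods. The change
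of measure goes back to Newman \cite{New86} (see also \cite{DM23,Hut22}),
and the proof of (d) is that of the hyperscaling inequality in
\cite{Hut21}. The dimension enters in (d), where the exponent of $\rho$
is $d/3=1$.

\begin{lemma}\label{lem:apriori}
Let $p\in[1/6,p_c]$ and $m,\rho\in[1,N]$.
\begin{enumerate}[(a)]
\item For $V\in[1,N^3]$, we have $\PP_p[|\cC(0)|\ge V]\le K^2V^{-1/2}$.
\item Let $x\in S\subset\Z^3$. The probability that the cluster of $x$ in
$S$ has fewer than $m^2/K^6$ vertices, and contains an open path of length
at least $m$ starting at $x$, is at most $N^{-100}$.
\item The probability that an open path of length at least $m$ starts at
$0$ is at most $K^6/m$.
\item We have $\sum_{|x|\le\rho}\tau_p(x)\le K^4\rho$.
\item If $p\le p_c-1/N$ and $v$ is uniform on the sphere, then the
expectation of $\sum_{x:|h(x)|\le m}\tau_p(x)$ is at most $K^5m$.
\end{enumerate}
\end{lemma}

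\begin{proof}
We begin with two general inequalities. First, for $q<p_c$ and $\ell\ge1$,
\begin{equation}\label{eq:long}
  \sum_x\PP_q[\text{an open path of length at least $\ell$ joins $0$ to $x$}]
  \le e\,\chi(q)\exp\Big(-\frac{\ell}{e\chi(q)}\Big).
\end{equation}
Indeed, let $i=\lfloor\ell/(e\chi(q))\rfloor$. The bound is trivial if
$i=0$. Otherwise there are at least $(\ell/i)^i$ ways to choose $i$
vertices on such a path, and each choice cuts it into $i+1$ edge-disjoint
connections. By the BK inequality, the sum is at most
$(i/\ell)^i\chi(q)^{i+1}\le\chi(q)e^{-i}$.

Second, let $V\in[K^4,N^3]$ be an integer, and set $\Delta=(KV)^{-1/2}$
and $q=p-\Delta$. Let $\mathcal A$ be an event that can be decided by
querying at most $6V$ edges, one after the other. We claim that
\begin{equation}\label{eq:change}
  \PP_p[\mathcal A]\le e^2\,\PP_q[\mathcal A]+e^{-cK}
  \qquad\text{and}\qquad \chi(q)\le K^{3/2}V^{1/2}.
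\end{equation}
The second inequality follows from \eqref{eq:H}. For the first, we may
assume that exactly $6V$ distinct edges are queried. The answers are
i.i.d.\ under both measures. The logarithm of their likelihood ratio
$d\PP_p/d\PP_q$ is a sum of $6V$ independent terms, each bounded by
$C\Delta$ in absolute value and with $\PP_p$-mean at most $C\Delta^2$.
Since $V\Delta^2=1/K$, Hoeffding's inequality shows that this sum exceeds
$2$ with $\PP_p$-probability at most $e^{-cK}$. This proves
\eqref{eq:change}.

(a) We may assume that $V$ is an integer and that $V\ge K^4$. The event
can be decided by exploring the cluster until $V$ vertices have been
found. By \eqref{eq:change} and Markov's inequality, its probability is at
most $e^2K^{3/2}V^{-1/2}+e^{-cK}$.

(b) The event is empty if $m\le K^6$. Otherwise, apply \eqref{eq:change}
with $V=\lceil m^2/K^6\rceil$. Then $\chi(q)\le2m/K^{3/2}$. By
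\eqref{eq:long}, the $\PP_q$-probability that an open path of length at
least $m$ starts at $x$ is at most $Ne^{-cK}$.

(c) This is trivial if $m\le K^6$. Otherwise (a) and (b) give the bound
$K^5/m+N^{-100}$.

(d) Let $\Lambda=\{x:|x|\le\rho\}$ and $M=\lceil K^2|\Lambda|^{2/3}\rceil$,
so that $M\le10K^2\rho^2$. With $Y$ as in (R2), Markov's inequality and
(a) give
\[
  \PP_p[Y\ge M]\le\frac{|\Lambda|}{M}\,\PP_p[|\cC(0)|\ge M]\le\frac1K .
\]
Hence $\PP_p[Y\ge KM]\le e^{-K/9}$. Using (a) again, we find
\[
  \EE_p[|\cC(0)\cap\Lambda|]\le\EE_p[|\cC(0)|\wedge KM]+|\Lambda|e^{-K/9}
  \le2K^2\sqrt{KM}+1\le K^4\rho .
\]

(e) The probability that $|h(x)|\le m$ is at most $1\wedge(m/|x|)$. By
(d), the ball $|x|\le m$ and each of the at most $C\log N$ dyadic annuli
between radii $m$ and $N$ contribute at most $2K^4m$. The points with
$|x|>N$ contribute at most $m\chi(p)/N\le Km$.
\end{proof}

\subsection{Rising paths}

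We now show that there are many short open paths that climb almost
without turning back. Let $1\le w<n$. For a path
$\gamma=(\gamma_0,\gamma_1,\dots)$, define its set of \defn{backtracked
levels} by
\[
  B(\gamma)=\{s\in\R:\text{there exist $i<i'$ with $h(\gamma_i)\ge s+w$
  and $h(\gamma_{i'})\le s$}\},
\]
and write $|B(\gamma)|$ for its Lebesgue measure. A path from $a$ to $b$
is \defn{rising} if
\[
  h(b)-h(a)\ge n/2,\qquad|\gamma|\le K^{10}n,\qquad|B(\gamma)|\le n/200 .
\]
This notion depends on $v$, $w$ and $n$. Let $Z(p)$ be the expected
number of vertices $b$ such that an open rising path goes from $0$ to
$b$, when $v$ is uniform on the sphere and the configuration is
independent with law $\PP_p$.

\begin{lemma}\label{lem:rising}
There exist $1\le w<n\le\sqrt N$ such that
\begin{equation}\label{eq:window}
  \log(n/w)\ge\frac{c\log N}{\log K},
\end{equation}
and such that $p=p_c-1/(K^{10}n)$ satisfies $Z(p)\ge n/K^9$.
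\end{lemma}

\begin{proof}
Let $p_0=p_c-1/N$. By (R1) and \eqref{eq:H}, $cN\le\chi(p_0)\le KN$. Call
a vertex $b$ \defn{far} if $|b|>N/K^5$ and $b$ is joined to $0$ by an open
path of length at most $K^2N$. By Lemma~\ref{lem:apriori}(d) and
\eqref{eq:long}, the expected number of far vertices under $\PP_{p_0}$ is
at least $cN-N/K-1$, which is at least $cN/2$. For each far $b$, choose a
shortest open path $\gamma^b$ from $0$ to $b$ by some fixed rule. For a
function $\varphi$ of $v$ and of a path, write
\[
  \MM[\varphi]=\EE\Big[\sum_{b\text{ far}}\varphi(v,\gamma^b)\Big],
\]
where $v$ is uniform and the configuration is independent with law
$\PP_{p_0}$.

\medskip
\emph{Choice of the window.} A \defn{crossing} of $[s,s+r]$ by $\gamma$ is
a subpath with one end at height at most $s$, the other end at height at
least $s+r$, and all remaining vertices at heights in $(s,s+r)$. Distinct
crossings of the same interval are edge-disjoint. Let $\nu_\gamma(s,r)$ be
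their number, and set
\[
  V_\gamma(r)=\int_\R\nu_\gamma(s,r)\,ds,\qquad F(r)=\MM[V_\gamma(r)] .
\]
These are non-increasing functions of $r$. Every crossing contains an edge
that passes through level $s$, so $V_\gamma(r)\le|\gamma|$. If $\gamma$
goes from $0$ to $b$, then $V_\gamma(r)\ge|h(b)|-r$, and
$|h(b)|\ge|b|/2$ with probability $1/2$. It follows that
\[
  N^2K^{-6}\le F(\sqrt N)\le F(1)\le\MM[|\gamma|]\le N^2K^3 .
\]
Let $\kappa=1/800$. Split $[1,\sqrt N]$ into
$\lceil9\log K/\log(1+\kappa)\rceil$ intervals of equal logarithmic
length. One of them, say $[w,n]$, satisfies $F(w)\le(1+\kappa)F(n)$, and
\eqref{eq:window} holds for it. By \eqref{eq:small}, the ratio $n/w$ is
larger than any fixed power of $K$.

\medskip
\emph{Most crossings are rising.} Fix $r\in[n/2,n]$, so that
$F(w)\le(1+\kappa)F(r)$. Let $\sigma$ be a crossing of $[s,s+r]$ by
$\gamma$, oriented upwards. Then $B(\sigma)\subset[s,s+r-w]$. For every
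$s'\in[s,s+r-w]$, the path $\sigma$ contains a crossing of $[s',s'+w]$,
and it contains at least two if $s'\in B(\sigma)$. Summing over the
crossings $\sigma$ of $[s,s+r]$, we get
\[
  \sum_\sigma\big(r-w+|B(\sigma)|\big)
  \le\int_s^{s+r-w}\nu_\gamma(s',w)\,ds' .
\]
Integrating over $s$ and applying $\MM$ gives
\[
  \MM\Big[\int\sum_\sigma|B(\sigma)|\,ds\Big]
  \le(r-w)\big(F(w)-F(r)\big)\le\kappa nF(r).
\]
A given edge belongs to a crossing of $[s,s+r]$ only for a set of $s$ of
measure at most $r+1\le2n$. Hence
\[
  \MM\Big[\int\sum_\sigma|\sigma|\,ds\Big]\le2nN^2K^3\le2nK^9F(r).
\]
By Markov's inequality, the crossings with $|B(\sigma)|>n/200$ contribute
at most $F(r)/4$ to $F(r)$, and so do those with $|\sigma|>K^{10}n$. The
rising crossings therefore contribute at least $F(r)/2\ge N^2/(2K^6)$.

Now integrate over $r\in[n/2,n]$. A given subpath is a crossing of
$[s,s+r]$ only for a set of pairs $(s,r)$ of area at most $1$. Thus
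\[
  \MM[\text{number of subpaths that are rising in one of their two
  orientations}]\ge\frac{nN^2}{4K^6}.
\]
By the BK inequality, the left-hand side is at most
$2\chi(p_0)^2Z(p_0)$. We conclude that $Z(p_0)\ge n/(8K^8)$.

\medskip
\emph{Thinning.} Let $R=K^{10}n\le N$ and $p=p_c-1/R\le p_0$. Keep each
$p_0$-open edge independently with probability $p/p_0\ge1-6/R$. The result
has law $\PP_p$. A rising path has at most $R$ edges, so it survives with
probability at least $c$. Hence $Z(p)\ge cZ(p_0)\ge n/K^9$.
\end{proof}

\subsection{Pioneers along a rising path}

Fix $w$, $n$ and $p$ as in Lemma~\ref{lem:rising}, and write
$\chi=\chi(p)$. By \eqref{eq:H}, $\chi\le K^{11}n$.

Define a measure on tuples $(v,b,\omega,\gamma,s)$ as follows. The vector
$v$ is uniform on the sphere, $b$ is given the counting measure on $\Z^3$,
and the configuration $\omega$ has law $\PP_p$. We keep only the triples
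for which there is an open rising path from $0$ to $b$, and we let
$\gamma$ be uniform among these paths. Finally, $s$ is given the Lebesgue
measure on $(0,h(b))$. The total mass $W$ of this measure is finite, and
\begin{equation}\label{eq:W}
  W\ge\frac n2\,Z(p)\ge\frac{n^2}{2K^9}\ge\frac{\chi^2}{K^{32}} .
\end{equation}
Let $\bP$ be the probability measure obtained by dividing by $W$.

Set $A=\lceil K^{50}\rceil$ and $m_j=wA^{j+1}$, and let $k$ be the largest
integer such that $m_k\le n/200$. By \eqref{eq:small} and
\eqref{eq:window},
\begin{equation}\label{eq:k}
  k\ge\frac{c\log N}{(\log K)^2}\ge1 .
\end{equation}
Under $\bP$, let $u$ be uniform on $[0,m_k)$ and independent of the other
variables. All the definitions of Section~\ref{sec:porous} now apply.

Let $z$ be the first vertex of $\gamma$ that belongs to $\cK_s$. It exists
because $b\in\cK_s$, and it is not the origin because $s>0$. The vertex
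$z^-$ preceding it on $\gamma$ has height less than $s$, since otherwise
it would be in $\cK_s$. Hence
\begin{equation}\label{eq:z}
  s\le h(z)<s+1,\qquad\text{and $0$ is connected to $z^-$ in
  $\Z^3\setminus\cK_s$.}
\end{equation}

\begin{lemma}\label{lem:lower}
For every $j\in\{1,\dots,k\}$,
\[
  \bP[(z,s)\text{ is a $j$-porous pioneer}]\ge2/5 .
\]
\end{lemma}

\begin{proof}
Write $m=m_j$ and $t=t_j(s)$, and let $\Sigma=\{s\le h<t\}$. The width
$t-s$ is uniform on $(0,m]$ and independent of $(v,b,\omega,\gamma,s)$.
Note that $w\le m_{j-1}=m/A$.

\medskip
\emph{Step 1: the cluster through which $\gamma$ crosses $\Sigma$.}
Consider the event
\[
  \cE=\{t<h(b),\quad t-s\ge m/100,\quad s\notin B(\gamma),\quad
  t-w\notin B(\gamma)\}.
\]
Since $h(b)\ge n/2$, $m\le n/200$ and $|B(\gamma)|\le n/200$, each of the
four conditions fails with probability at most $1/100$. Thus
$\bP[\cE]\ge96/100$.

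On $\cE$, let $i$ be the last index with $h(\gamma_i)<s$, and let $i'$ be
the first index with $h(\gamma_{i'})\ge t$. The last two conditions in
$\cE$ give
\begin{equation}\label{eq:heights}
  h(\gamma_l)<s+w\ \text{ for }l\le i,\qquad
  h(\gamma_l)>t-w\ \text{ for }l\ge i' .
\end{equation}
In particular $i<i'$. The path $(\gamma_{i+1},\dots,\gamma_{i'-1})$ lies in
$\Sigma$ and has length at least $t-s-2\ge m/200$. Let $X$ be its cluster
in $\Sigma$.

\medskip
\emph{Step 2: $X$ is large.} We apply Lemma~\ref{lem:apriori}(b) with
$S=\Sigma$, for fixed $v$, $s$ and $t$. The vertices $b$ and
$\gamma_{i+1}$ lie in $\Lambda_N$, and $0<s<N$. Also $W\ge1/N$ by
\eqref{eq:W}. A union bound gives
\[
  \bP[\cE,\ |X|<m^2/K^7]\le W^{-1}|\Lambda_N|^2\,N\cdot N^{-100}\le1/100 .
\]

\medskip
\emph{Step 3: most of $X$ is late or early.} Recall that $y\in\cC(b)$ is
$j$-late if it is not connected to $b$ in $\{h\ge h(y)-m_{j-1}\}$. Say
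that $y$ is \defn{early} if it is not connected to $0$ in
$\{h\le h(y)+m_{j-1}\}$, and \defn{central} if it is neither $j$-late nor
early.

Let $y$ be central. Take an open path from $0$ to $y$ in
$\{h\le h(y)+m_{j-1}\}$ and an open path from $y$ to $b$ in
$\{h\ge h(y)-m_{j-1}\}$. Let $x$ be the first vertex of the former that
lies on the latter. Then $|h(y-x)|\le m_{j-1}$, and the connections
$0\lr x$, $x\lr b$ and $x\lr y$ occur disjointly. By the BK inequality and
Lemma~\ref{lem:apriori}(e), the expected number of pairs $(b,y)$ with $y$
central is at most $\chi^2K^5m_{j-1}$.

A given vertex lies in $\Sigma$ only for a set of $s$ of measure at most
$m$. By \eqref{eq:W}, the $\bP$-expected number of central vertices in
$\Sigma$ is therefore at most $K^{37}m^2/A$. By Markov's inequality, this
number exceeds $m^2/(3K^7)$ with probability at most $3K^{44}/A\le1/100$.

Let $\cE_{\mathrm{late}}$ be the event that $\cE$ occurs and at least one
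third of the vertices of $X$ are $j$-late. Define $\cE_{\mathrm{early}}$ in
the same way. If at most one third of $X$ is central, one of these events
occurs. Steps 1 to 3 thus give
\begin{equation}\label{eq:either}
  \bP[\cE_{\mathrm{late}}\cup\cE_{\mathrm{early}}]\ge94/100 .
\end{equation}

\medskip
\emph{Step 4: exchanging the two ends.} Consider the map
\[
  (v,b,\omega,\gamma,s,t)\longmapsto
  (-v,\ -b,\ \omega-b,\ \bar\gamma-b,\ h(b)-t,\ h(b)-s),
\]
where $\bar\gamma$ is the reversal of $\gamma$, and $\omega-b$ is the
translate of $\omega$ by $-b$. The new height of the vertex $y-b$ is
$h(b)-h(y)$, and the new set of backtracked levels is
$h(b)-w-B(\gamma)$. The map is therefore a bijection between the open
rising paths of the old triple and those of the new one. It also exchanges
the last two conditions in $\cE$.

Given the other variables, $(s,t)$ has constant density on the region
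$\{0<s<t<h(b),\ t-s\le m\}$, and the map preserves this region and its
Lebesgue measure. Hence it preserves the restriction of $\bP$ to $\cE$.
Almost surely no vertex has height exactly $s$ or $t$, and then the map
sends $X$ to $X-b$. It exchanges $j$-late and early vertices. We deduce
that $\cE_{\mathrm{late}}$ and $\cE_{\mathrm{early}}$ have the same
probability. By \eqref{eq:either},
\begin{equation}\label{eq:late}
  \bP[\cE_{\mathrm{late}}]\ge47/100 .
\end{equation}

\medskip
\emph{Step 5: $X$ is the cell of $(z,s)$.} Call a vertex of $\gamma$ a
\defn{fork} if it is the starting point of an open path of length at least
$m/200$ that shares no edge with $\gamma$.

Suppose that $\cE$ occurs and $z\notin X$. Since $z\in\cK_s$, there is an
open path from $z$ to $b$ in $\{h\ge s\}$. Stop it at its first vertex of
height at least $t-w-1$, and call the result $\pi$. All the vertices of
$\pi$ have heights in $[s,t-w)$. So $\pi$ lies in the cluster of $z$ in
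$\Sigma$, which is disjoint from $X$. By \eqref{eq:heights}, $\pi$ can meet
$\gamma$ only at heights in $[s,s+w)$. After its last visit to $\gamma$, it
makes at least $t-s-2w-1\ge m/200$ further steps. Hence there is a fork
with height in $[s,s+w)$.

By the BK inequality and Lemma~\ref{lem:apriori}(c), the expected number
of pairs $(b,x)$ with $x$ a fork is at most $200\chi^2K^6/m$. Each fork has
its height in $[s,s+w)$ for a set of $s$ of measure $w$. By \eqref{eq:W},
\[
  \bP[\cE,\ z\notin X]\le200K^{38}w/m\le1/100 .
\]
By \eqref{eq:z}, we also have $\bP[h(z)\ge t_0(s)]\le1/m_0\le1/100$.

If $\cE_{\mathrm{late}}$ occurs and neither of these two events does, then
$(z,s)$ is a pioneer with $Q_j(z,s)=X$, and it is $j$-porous. By
\eqref{eq:late}, this has probability at least $45/100$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Call a pioneer \defn{very porous} if it is $j$-porous for at least $k/5$
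values of $j$. Let $\mathcal H$ be the event that $(z,s)$ is a very porous
pioneer. By Lemma~\ref{lem:lower}, the expected proportion of indices $j$
for which $(z,s)$ is a $j$-porous pioneer is at least $2/5$. This
proportion is at most $1/5$ outside $\mathcal H$, so
\begin{equation}\label{eq:lowerH}
  \bP[\mathcal H]\ge1/4 .
\end{equation}

To bound $\bP[\mathcal H]$ from above, translate the whole picture so that
$b$ is the origin. The sum over $b$ becomes a sum over the starting point
$a$ of $\gamma$, and $u$ remains uniform modulo $m_k$ and independent.
Let $P_s$ be the set of vertices $y$ such that $h(y)<s+1$ and $(y,s)$ is a
very porous pioneer. By \eqref{eq:z}, on $\mathcal H$ the vertex $a$ is
connected in $\Z^3\setminus\cK_s$ to a neighbour of a vertex of $P_s$.

Fix $v$, $u$ and $s$. Condition on $\cK_s$ and on the states of the edges
having an endpoint in $\cK_s$. This determines $P_s$, by
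Lemma~\ref{lem:cells}(c), and the remaining edges are still independent
with parameter $p$. The conditional expectation of the number of possible
vertices $a$ is therefore at most $6\chi|P_s|$.

A vertex $y$ can belong to $P_s$ only if $s\in(h(y)-1,h(y)]$.
Proposition~\ref{prop:porous} then gives, for every configuration in which
$\cC(0)$ is finite,
\[
  \int_\R|P_s|\,ds\le\Big|\bigcup_sP_s\Big|\le(2/3)^{k/5}\,|\cC(0)| .
\]
Taking expectations and using \eqref{eq:W}, we obtain
\[
  \bP[\mathcal H]\le W^{-1}\,6\chi^2(2/3)^{k/5}\le6K^{32}(2/3)^{k/5}.
\]
Together with \eqref{eq:lowerH}, this shows that $k\le C\log K$. By
\eqref{eq:k}, $\log N\le C(\log K)^3$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:theorem}

We prove the three items with the constants $c_1$, $c_2=c_1/4$ and
$c_3=c_2/3$ respectively, where $c_1=(4C_0)^{-1/3}$. The theorem then holds
with $c=c_3$. Each proof is by contradiction, and $C'$ denotes a constant
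that may depend on the assumed bound but not on $n$ or $V$.

\subsection{Proof of Item~(\ref{it:chi})}

Suppose that $\chi(p_c-1/n)<nf_{c_1}(n)$ for all large integers $n$. Since
$\chi$ is increasing,
\[
  \chi(p_c-1/r)\le C'f_{c_1}(N^2)\,r\qquad\text{for all }r\in[10,N^2].
\]
For large $N$, the hypotheses of Lemma~\ref{lem:key} are thus satisfied
with $K=f_{c_1}(N^3)$. The lemma gives
$\log N\le3C_0c_1^3\log N=\frac34\log N$, which is false.

\subsection{Proof of Item~(\ref{it:vol})}

Write $f=f_{c_2}$, and suppose that
$\PP_{p_c}[|\cC(0)|\ge V]\le C'f(V)V^{-1/2}$ for all integers $V\ge1$. Let
$n$ be large and set $\lambda=n^{-2}f(n)^{-4}$. We have
$f(n^3)\le f(n)^{3/2}$ and $\lambda n^3\ge\sqrt n$. Splitting the sum at
$V=n^3$, we find
\[
  S:=\sum_{V\ge1}e^{-\lambda V}\,\PP_{p_c}[|\cC(0)|\ge V]
  \le C'f(n)^{3/2}\lambda^{-1/2}=C'nf(n)^{7/2}.
\]
The quantity $\mathsf m$ of (R3), taken at $p=p_c$, satisfies
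\[
  \mathsf m=(e^{\lambda}-1)S\le C'f(n)^{-1/2}/n\le1/n .
\]
Hence $q=p_c(1-\mathsf m)\ge p_c-1/n$. Summing (R3) over $V$ gives
\[
  \chi(p_c-1/n)\le\chi(q)\le2S<nf(n)^4=nf_{c_1}(n)
\]
for all large $n$. This contradicts Item~(\ref{it:chi}).

\subsection{Proof of Item~(\ref{it:arm})}

Write $f=f_{c_3}$ and $\pi(n)=\PP_{p_c}[0\lr\partial\Lambda_n]$, and
suppose that $\pi(n)\le C'f(n)/n$ for all $n\ge1$. If $\|x\|_\infty\ge3$,
a connection from $0$ to $x$ produces an arm in each of two disjoint boxes
of radius $\lfloor\|x\|_\infty/3\rfloor$. Thus
$\tau_{p_c}(x)\le\pi(\lfloor\|x\|_\infty/3\rfloor)^2$, and
\[
  \sum_{x\in\Lambda_n}\tau_{p_c}(x)\le C'nf(n)^2 .
\]
Given an integer $V\ge1$, let $n=\lceil\sqrt V\rceil$. A cluster
$\cC(0)$ with at least $V$ vertices either reaches $\partial\Lambda_n$ or
has at least $V$ vertices in $\Lambda_n$. By Markov's inequality,
\[
  \PP_{p_c}[|\cC(0)|\ge V]\le\pi(n)+\frac1V\sum_{x\in\Lambda_n}\tau_{p_c}(x)
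  \le C'f(V)^2V^{-1/2}.
\]
For all large $V$, this is smaller than
$f(V)^3V^{-1/2}=f_{c_2}(V)V^{-1/2}$, which contradicts
Item~(\ref{it:vol}). \qed

\end{document}
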